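# Space Complexity of Minimum $s$–$t$ Cut Problems in Single-Pass Streams

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine, up to polylogarithmic factors, the memory needed to approximate a minimum $s$–$t$ cut, or equivalently the maximum flow value, in one pass over an insertion-only stream. For simple graphs and $1/n\le\varepsilon\le1/4$, the space complexity of a $(1+\varepsilon)$-approximation is
$$\widetilde\Theta\big(\min\{n/\varepsilon^{2},\ n^{4/3}/\varepsilon^{2/3}\}\big).$$
The algorithm is deterministic, handles all pairs $s,t$ at once, and improves on cut sparsifiers when $\varepsilon\ll n^{-1/4}$. The lower bound holds for randomized algorithms that report only the value for one fixed pair. For weighted graphs the complexity is $\widetilde\Theta(\min\{n/\varepsilon^2,n^2\})$, so the $\widetilde O(n/\varepsilon)$ bound known for global minimum cut does not extend to $s$–$t$ cuts. The same tight bound follows for estimating the maximum cut value. Finally, in one pass over a randomly ordered simple graph, $\widetilde O(n^{3/2})$ bits suffice to find exact minimum cuts for all pairs, and $\Omega(n^{3/2})$ bits are needed for one pair.

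## 1 Introduction

A graph streaming algorithm reads the edges of an $n$-vertex graph one at a time and keeps only a small summary. We ask how small the summary can be if it must reveal $\lambda_G(s,t)$, the minimum weight of a cut separating vertices $s$ and $t$. This number is also the value of a maximum $s$–$t$ flow. The corresponding question for the global minimum cut has been answered in the last two years. For $s$–$t$ cuts, a polynomial gap has remained.

### 1.1 Adversarial Streams

For $S\subseteq V$, let $\partial_G S$ be the set of edges with exactly one endpoint in $S$, and let $w_G(S)$ be their total weight. The standard tool for cut problems is due to Benczúr and Karger [BK96].

**Definition 1.1 (Cut Sparsifier).** A weighted graph $H$ is a $(1+\varepsilon)$ cut sparsifier of $G$ if $w_H(S)\in(1\pm\varepsilon)w_G(S)$ for every $S\subseteq V$.

One pass and $\widetilde O(n/\varepsilon^2)$ bits suffice to build a sparsifier [AG09, KLM+17], and hence to approximate every minimum $s$–$t$ cut. Andoni et al. [ACK+16] showed that the factor $1/\varepsilon^2$ is necessary for preserving all cuts. They also showed that $\widetilde O(n/\varepsilon)$ bits suffice for a *for-each* sketch, which is accurate on any one fixed cut with high probability.

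Ding, Garces, Li, Lin, Nelson, Shah and Woodruff [DGL+25] used this gap to approximate the global minimum cut in $\widetilde O(n/\varepsilon)$ space. They maintain the degree-preserving for-each sparsifier of Chu et al. [CGP+18] by merge-and-reduce. A coarse sparsifier narrows the search to polynomially many cuts, and only those must be evaluated accurately. Liu, Nguyen, Shah and Woodruff [LNSW26b] extended the bound to dynamic streams.

There can be exponentially many minimum $s$–$t$ cuts, so this argument does not apply to them directly. To our knowledge, no single-pass algorithm has improved on $\widetilde O(\min\{n/\varepsilon^2,n^2\})$. The best lower bound we know of for the value is $\Omega(n/\varepsilon)$, from the Index constructions of [Zel11, DGL+25]. Sparsifier lower bounds do not close the gap, because they query exponentially many cuts, while a randomized algorithm for $\lambda_G(s,t)$ has to get only one number right.

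**Question 1.** *How much memory is needed to approximate a minimum $s$–$t$ cut within a factor $1+\varepsilon$ in one pass?*

The situation for maximum cut is similar. Kapralov and Krachun [KK19] proved that estimating its value within any constant factor below $2$ takes $\Omega(n)$ bits. Liu, Nguyen, Singer and Woodruff [LNSW26a] recently proved an $\Omega(n\log n/\varepsilon^2)$ bound for estimating the value *deterministically*.

### 1.2 Random-Order Streams

Computing $\lambda_G(s,t)$ exactly in one adversarial pass takes $\Omega(n^2)$ bits, even for simple graphs, by the construction of [Zel11]. With two passes over a simple graph, Rubinstein, Schramm and Weinberg [RSW18] achieved $\widetilde O(n^{5/3})$ space. Kenneth-Mordoch and Krauthgamer [KK25] improved this to $\widetilde O(n^{3/2})$ for all pairs.

For the global minimum cut of a simple graph, [DGL+25] showed that a uniformly random arrival order can replace the second pass. A prefix of the stream determines which later edges are worth storing.

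**Question 2.** *How much memory is needed to compute a minimum $s$–$t$ cut exactly in one pass over a randomly ordered simple graph?*

We answer both questions up to polylogarithmic factors.

## 2 Preliminaries

Graphs are undirected, and *simple* means unweighted without parallel edges. Weights are polynomially bounded integers. Space is measured in bits. We assume that $n$ is sufficiently large and write $\ell=\lceil\log_2 n\rceil$. Tildes hide powers of $\ell$. We write $E[U]$ for the edges inside $U$, and $f(A)=\sum_{a\in A}f(a)$.

### 2.1 Expanders

A graph $X$ is an *$r$-expander* if $|\partial_XU|\ge r|U|$ whenever $|U|\le|V(X)|/2$. The next two lemmas are standard.

**Lemma 2.1.** The vertices of any $n$-vertex graph can be partitioned into sets that induce $r$-expanders, with at most $rn\ell$ edges between different sets.

*Proof.* While a part contains a set $U$ violating the definition, split $U$ off and charge $r$ to each of its vertices. This pays for the edges cut. The part containing a vertex at least halves whenever that vertex is charged. ∎

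### 2.2 Short Even Cycles

**Lemma 2.2.** The edges of a simple graph on at most $n$ vertices can be partitioned into even cycles of length at most $2\ell$ and a remainder $Y$ that has at most $4|U|$ edges inside every vertex set $U$.

*Proof.* Remove such cycles for as long as possible. If more than $4|U|$ edges remain inside $U$, then more than $2|U|$ of them form a bipartite graph. Repeatedly deleting vertices of degree at most $2$ leaves a nonempty bipartite graph of minimum degree at least $3$. Breadth-first search in this graph finds a cycle of length at most $2\ell$, and the cycle is even. This is a contradiction. ∎

### 2.3 Concentration and the Index Problem

If $Z_i$ are independent, have mean zero, and range over intervals of length $2a_i$, then Hoeffding's inequality gives
$$\Pr\Big[\big|\textstyle\sum_i Z_i\big|>y\Big]\le2\exp\big(-y^2/(2\textstyle\sum_i a_i^2)\big).\tag{1}$$
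If $Z$ counts the marked items in a uniform sample without replacement and has mean $\nu$, then the Chernoff bounds apply [Hoe63]:
$$\Pr[Z\le\nu/2]\le e^{-\nu/8},\qquad \Pr[Z\ge\nu+y]\le e^{-y/3}\quad\text{for }y\ge\nu.\tag{2}$$

**Lemma 2.3 (Index; see [KNR99]).** Let $x\in\{0,1\}^q$ and $j\in[q]$ be uniform and independent. Given $j$ and a message of at most $q/100$ bits computed from $x$, the bit $x_j$ cannot be guessed with probability above $0.6$.

## 3 Overview of Results

The table summarizes the single-pass space complexity of minimum $s$–$t$ cut.

| Order | Graph | Accuracy | Upper bound | Lower bound |
|---|---|---|---|---|
| Adversarial | Simple | $1+\varepsilon$, $\varepsilon\ge n^{-1/4}$ | $\widetilde O(n/\varepsilon^2)$ [AG09] | $\widetilde\Omega(n/\varepsilon^2)$ (Thm. 2) |
| Adversarial | Simple | $1+\varepsilon$, $\frac1n\le\varepsilon\le n^{-1/4}$ | $\widetilde O(n^{4/3}/\varepsilon^{2/3})$ (Thm. 1) | $\widetilde\Omega(n^{4/3}/\varepsilon^{2/3})$ (Thm. 2) |
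| Adversarial | Weighted | $1+\varepsilon$, $\varepsilon\ge n^{-1/2}$ | $\widetilde O(n/\varepsilon^2)$ [KLM+17] | $\widetilde\Omega(n/\varepsilon^2)$ (Thm. 2) |
| Random | Simple | Exact | $\widetilde O(n^{3/2})$ (Thm. 5) | $\Omega(n^{3/2})$ (Thm. 6) |

Throughout, $1/n\le\varepsilon\le1/4$, and
$$B(n,\varepsilon)=\min\{n/\varepsilon^2,\ n^{4/3}/\varepsilon^{2/3}\}.$$

**Theorem 1.** A deterministic one-pass algorithm with $\widetilde O(B(n,\varepsilon))$ space computes, from a simple graph $G$, a weighted subgraph $H$ with the following property. For all $s\ne t$, we have $\lambda_H(s,t)\in(1\pm\varepsilon)\lambda_G(s,t)$, and every minimum $s$–$t$ cut of $H$ has value at most $(1+\varepsilon)\lambda_G(s,t)$ in $G$.

At $\varepsilon=n^{-1/2}$, for example, a cut sparsifier saves nothing over storing the graph, while Theorem 1 uses $\widetilde O(n^{5/3})$ bits. The deterministic algorithm uses exhaustive search. A randomized version runs in polynomial time.

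Both terms of $B(n,\varepsilon)$ are necessary.

**Theorem 2.** Suppose a randomized one-pass algorithm, given $s$ and $t$ in advance, outputs a number in $(1\pm\varepsilon)\lambda_G(s,t)$ with probability at least $2/3$. Then it needs

1. $\widetilde\Omega(\min\{n/\varepsilon^2,n^2\})$ bits on weighted graphs;
2. $\widetilde\Omega(B(n,\varepsilon))$ bits on simple graphs.

The proofs give tight bounds for two other problems.

**Corollary 3.** The randomized one-pass space complexity of estimating the maximum cut value of a weighted graph within $1\pm\varepsilon$ is $\widetilde\Theta(\min\{n/\varepsilon^2,n^2\})$.

**Corollary 4.** The deterministic one-pass space complexity of estimating the global minimum cut value of a simple graph within $1\pm\varepsilon$ is $\widetilde\Theta(B(n,\varepsilon))$.

Corollary 4 was known for $\varepsilon\ge n^{-1/4}$ [DGL+25]. We then turn to random order.

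**Theorem 5.** With high probability, one pass over a randomly ordered simple graph and $\widetilde O(n^{3/2})$ space suffice to build a data structure that reports a minimum $s$–$t$ cut and its exact value for every pair $s\neq t$.

**Theorem 6.** Computing $\lambda_G(s,t)$ exactly for one fixed pair, with probability at least $2/3$, in one pass over a randomly ordered simple graph requires $\Omega(n^{3/2})$ bits.

### 3.1 Our Techniques

**Approximate minimum $s$–$t$ cut.** We follow the plan of [DGL+25]: run degree-preserving short-cycle sampling [CGP+18] inside merge-and-reduce, and ask for high accuracy only on cuts that survive a coarse test. We replace their polynomial bound on the number of survivors by a count that is exponential but affordable.

In a simple graph, the survivors have $O(n)$ edges. Inside an $r$-expander, such a cut has a side with $k=O(n/r)$ vertices. As in [ACK+16], preserving degrees confines the error to the at most $k^2$ edges within that side, so its standard deviation is about $k$. A union bound over the $n^k$ possible sides costs a further factor of about $\sqrt k$. Setting $k^{3/2}=\varepsilon n$ gives $r=(n/\varepsilon^2)^{1/3}$ stored edges per vertex.

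**The lower bound.** We make one number depend on nearly all the bits of a dense graph. Alice superimposes about $d$ strings on an $N\times d$ bipartite graph using rows of a Hadamard matrix. A related encoding was used for directed cut sketches in [CLL+24]. Bob selects one string by attaching the right-hand vertices to $s$ or $t$.

The selected string acts as supplies and demands at the left-hand vertices. Bob connects these vertices so that the maximum flow evaluates many parities of the string. This is a variant of the hidden hypermatching problem of Verbin and Yu [VY11]. Parities of logarithmic length make the problem hard, and cost only polylogarithmic factors in the gap.

**Random order.** In a simple graph, minimum $s$–$t$ cuts barely split the cores of expanders. This structure comes from the friendly cut sparsifiers of [AKT22], and replacing cores by stars comes from [KK25]. Following the prefix method of [DGL+25], we show that suitable cores can be identified from the first $\widetilde O(n^{3/2})$ edges. For the lower bound, we embed an Index instance whose query consists of just two edges, and use a random split of the input as in [CCM16].

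### 3.2 Open Problems

We have not optimized logarithmic factors. Also, the algorithm of Theorem 1 does not handle deletions.

**Question 3.** *Is $\widetilde O(n^{4/3}/\varepsilon^{2/3})$ space achievable for simple graphs in dynamic streams when $\varepsilon\ll n^{-1/4}$?*

## 4 Sparsification and Minimum $s$–$t$ Cut in Worst-Case Streams

Section 4.1 shows how to discard half the edges of an expander. Section 4.2 applies this step in a stream, and Section 4.3 deduces Theorem 1. Sections 4.4 and 4.5 contain the lower bounds.

### 4.1 Halving an Expander

**Lemma 4.1.** Let $X$ be a simple $1$-expander on at most $n$ vertices. There is a signing $\sigma:E(X)\to\{\pm1\}$ such that, for every $U$ with $|U|\le|V(X)|/2$,
$$|\sigma(\partial_XU)|\le5\ell\sqrt{|U|\cdot\min\{|U|^2,|\partial_XU|\}}.$$
A polynomial-time randomized procedure finds one with probability $1-O(n^{-4})$.

*Proof.* Fix a nonempty $U$ as in the statement and put $\mu=\min\{|U|^2,|\partial_XU|\}$. By expansion, $\mu\ge|U|$. Every signed graph satisfies
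$$\sigma(\partial U)=\sum_{v\in U}\sigma(\partial\{v\})-2\sigma(E[U]).\tag{3}$$
Decompose $X$ by Lemma 2.2. We sign the remainder and the cycles separately, without reference to $U$.

For the remainder $Y$, join a dummy vertex to all odd-degree vertices and alternate signs along an Euler tour of each component. After the dummy is removed, every signed degree has absolute value at most $3$. By (3),
$$|\sigma(\partial_YU)|\le3|U|+8|U|\le11\sqrt{|U|\mu}.$$

On each cycle $C$, independently choose one of the two alternating signings. Its contribution to $\sigma(\partial_XU)$ is $\pm a_C$ with a uniform sign, where $0\le a_C\le2\ell$. Clearly $a_C\le|C\cap\partial_XU|$. All signed degrees in $C$ vanish, so (3) also gives $a_C\le2|C\cap E[U]|$.

Since $X$ is simple, $2|E[U]|\le|U|^2$. Therefore $\sum_Ca_C\le\mu$ and $\sum_Ca_C^2\le2\ell\mu$. By (1), the cycles contribute more than $4\ell\sqrt{|U|\mu}$ in absolute value with probability at most $2e^{-4\ell|U|}\le2n^{-5|U|}$. Summing over $U$ gives $O(n^{-4})$. Finally, $4\ell+11\le5\ell$. ∎

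### 4.2 Main Algorithm

The algorithm keeps buffers $B_0,B_1,\dots$ of edges. An edge in $B_i$ has weight $2^i$.

> **Algorithm 1: SmallCutSparsifier$(r)$**
>
> 1. Insert each arriving edge into $B_0$.
> 2. After each arrival, while some $B_i$ has more than $rn\ell$ edges:
>    - Find an $r$-expander $X\subseteq B_i$ with at least one edge (Lemma 2.1).
>    - Sign $X$ by Lemma 4.1. Negate the signing if more than half its edges are positive.
>    - Delete $E(X)$ from $B_i$ and insert the positive edges into $B_{i+1}$.
> 3. Return the weighted union $H$ of the buffers.

**Lemma 4.2.** For $r\ge900\ell^4$ and simple $G$, Algorithm 1 uses $\widetilde O(nr)$ space, and every $S\subseteq V$ satisfies
$$|w_H(S)-w_G(S)|\le10\ell^2\,w_G(S)\cdot\min\Big\{\frac1{\sqrt r},\ \sqrt{\frac{w_G(S)}{r^3}}\Big\}.$$

*Proof.* Let $G_i\subseteq G$ consist of all edges ever inserted into $B_i$. Then $|E(G_i)|\le n^2/2^i$, so only buffers with $i<\ell$ can overflow. The expanders removed from $B_i$ are edge-disjoint subgraphs of $G_i$.

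Fix $S$ and define
$$c_i=2^i|\partial_{G_i}S|,\qquad \theta=5\ell\min\big\{r^{-1/2},\ \sqrt{c_0/r^3}\big\}.$$
Consider a removed expander $X$ with signing $\sigma_X$. Let $U$ be the smaller of $V(X)\cap S$ and $V(X)\setminus S$, and let $b_X=|\partial_XU|$. We have $|U|\le b_X/r$ and $b_X\le c_0$. Lemma 4.1 gives
$$|\sigma_X(\partial_XS)|\le5\ell\min\big\{b_X/\sqrt r,\ (b_X/r)^{3/2}\big\}\le\theta b_X.$$

Put $\delta_i=2^i\sum_X\sigma_X(\partial_XS)$, summing over the expanders removed from $B_i$. Edge-disjointness gives $|\delta_i|\le\theta c_i$. Positive edges double in weight and negative edges disappear, so at the end of the stream
$$c_{i+1}+2^i|\partial_{B_i}S|=c_i+\delta_i.$$
In particular, $c_i\le(1+\theta)^ic_0$. Summing the displayed identity over $i$ yields
$$|w_H(S)-c_0|\le\sum_{i<\ell}|\delta_i|\le\big((1+\theta)^\ell-1\big)c_0\le2\ell\theta c_0,$$
where the last step uses $\ell\theta\le1/6$.

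**Space Complexity.** After each arrival is processed, at most $(\ell+1)rn\ell$ edges are stored. Step 2 never increases the number stored. Expanders and signings can be found deterministically by enumerating vertex subsets and sign vectors, reusing $\widetilde O(nr)$ space. ∎

**Time Complexity.** To obtain polynomial time, use the random signing of Lemma 4.1. In Lemma 2.1, find cuts with the randomized $O(\log^2n)$-approximation for edge expansion of [KRV09], which uses polylogarithmically many maximum flow computations and near-linear space. The number of edges between parts grows by a factor $O(\log^2n)$, and we raise the buffer threshold by the same factor. The analysis is otherwise unchanged. There are at most $n^2$ signings, so all succeed with high probability.

### 4.3 Approximate Minimum $s$–$t$ Cut Algorithm

*Proof of Theorem 1.* Run Algorithm 1 with $r=\lceil900\ell^4B(n,\varepsilon)/n\rceil$. Lemma 4.2 gives two guarantees:

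- Every cut is preserved within $1\pm1/3$.
- Every cut with $w_G(S)\le2n$ is preserved within $1\pm\varepsilon/3$.

For the second guarantee, use the first term of the minimum in Lemma 4.2 when $B(n,\varepsilon)=n/\varepsilon^2$, and the second term otherwise.

Since $\lambda_G(s,t)\le\deg(s)<n$, we have $\lambda_H(s,t)\le(1+\varepsilon/3)\lambda_G(s,t)<4n/3$. By the first guarantee, a minimum $s$–$t$ cut $S$ of $H$ therefore has $w_G(S)\le2n$. The second guarantee now gives
$$(1-\varepsilon/3)\lambda_G(s,t)\le(1-\varepsilon/3)w_G(S)\le\lambda_H(s,t)\le(1+\varepsilon/3)\lambda_G(s,t).$$
Both claims follow. ∎

### 4.4 Approximate Minimum $s$–$t$ Cut Lower Bound

**A parity problem.** For large $q$, put $\tau=\lceil4\log_2q\rceil$ and $h=\lfloor q/(1000\tau^2)\rfloor$. Alice holds independent uniform strings $x^1,\dots,x^I\in\{0,1\}^q$.

Bob holds a uniform index $i\in[I]$ and a list $P$ of $h$ independent uniform tuples from $[q]^\tau$. Write $Px\in\mathbb F_2^h$ for the parities of $x$ on these tuples. Bob also receives
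$$b=Px^i+\zeta\mathbf 1,$$
where $\zeta$ is a fair bit. He must guess $\zeta$ after one message from Alice.

**Lemma 4.3.** If the message has at most $Iq/1000$ bits, Bob succeeds with probability at most $0.51$.

*Proof.* We use the collision argument behind the leftover hash lemma. By averaging, assume that the message $\Pi$ is deterministic. Subadditivity of entropy gives $\mathbb E_i\,\mathrm H(x^i\mid\Pi)\ge q-q/1000$.

Given $(\Pi,i)$, call a string *heavy* if its conditional probability of being $x^i$ exceeds $2^{-3q/4}$. There are at most $2^{3q/4}$ heavy strings. If $x^i$ is heavy with overall probability $p_0$, the entropy above is at most $1+q-p_0q/4$. Thus $p_0\le0.004+4/q$.

Fix $(\Pi,i)$. Let $p$ be the conditional distribution of $x^i$ restricted to non-heavy strings, without renormalizing, and let $\pi$ be its mass. Let $P_*p$ be its image under $P$, and let $\mathsf u$ be uniform on $\mathbb F_2^h$. By Cauchy–Schwarz,
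$$\mathbb E_P\|P_*p-\pi\mathsf u\|_1^2\le2^h\sum_{x,x'}p(x)p(x')\Pr_P[Px=Px']-\pi^2.$$

If $x$ and $x'$ differ in a fraction $\delta$ of positions, the collision probability is $2^{-h}(1+(1-2\delta)^\tau)^h$. For each $x$, at most $2\cdot2^{0.47q}$ strings $x'$ have $\delta\notin[0.1,0.9]$. The right side is therefore at most
$$(1+0.8^\tau)^h-1+2^{h+1+0.47q-0.75q}.$$
This is $o(1)$, because $0.8^\tau\le q^{-1.2}$ and $h=o(q)$.

It follows that replacing $Px^i$ by an independent uniform vector changes the joint distribution of Bob's view and $\zeta$ by at most $p_0+o(1)\le0.01$ in total variation. After this replacement, his view is independent of $\zeta$. ∎

Call a tuple *clean* if each of its entries occurs only once in the whole list. A tuple fails to be clean with probability at most $h\tau^2/q\le0.001$. By Markov's inequality, at least $h/2$ tuples are clean with probability at least $0.998$.

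**From parities to cuts.** The next lemma turns a parity instance into a cut problem in which Alice's string affects only a linear term.

**Lemma 4.4.** Let $L$ be a set of $N\ge9q$ vertices. One can define a vector $\alpha^x\in\{-1,0,1\}^L$ from $x$ alone, and a vector $\beta\in\{-4,\dots,4\}^L$ and a graph $\Gamma$ on $L$ with at most $2N$ edges from $(P,b)$ alone, such that
$$\min_{S\subseteq L}\big(|\partial_\Gamma S|+\alpha^x(S)+\beta(S)\big)=-2\cdot\#\{\text{clean tuples }j:(Px)_j\ne b_j\}.$$
For uniform $x$, each coordinate of $\alpha^x$ is either a uniform sign or identically zero.

*Proof.* We build a directed graph $D$ on $L$. For every $e\in[q]$ and $a,a'\in\{0,1\}$, reserve two vertices joined by an arc, called the *switch* $(e,a,a')$. It points from the first vertex to the second if $a\oplus a'=x_e$, and backward otherwise.

Suppose the $j$th tuple $(e_1,\dots,e_\tau)$ is clean. Reserve vertices $z_{k,a}$ for $0\le k\le\tau$ and $a\in\{0,1\}$. For each $k\ge1$ and each $a,a'$, add an arc from $z_{k-1,a}$ to the first vertex of switch $(e_k,a,a')$, and an arc from its second vertex to $z_{k,a'}$. Call $z_{0,0}$ the source and $z_{\tau,b_j}$ the sink of this gadget.

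The first vertex of a backward switch has no outgoing arc. Hence the sink is reachable from the source exactly when $(Px)_j=b_j$. Different gadgets are vertex-disjoint. In total we use at most $8q+2(\tau+1)h\le9q$ vertices and $12q$ arcs.

Let $\Gamma$ be the underlying undirected graph, which does not depend on $x$. Let $\alpha^x$ be out-degree minus in-degree in the switches. Let $\beta$ be the same difference in the other arcs, plus $2$ at sinks and minus $2$ at sources. Then
$$|\partial_\Gamma S|+\alpha^x(S)+\beta(S)=2\big(\#\text{arcs leaving }S+\#\text{sinks in }S-\#\text{sources in }S\big).$$

A gadget contributes $-2$ exactly when $S$ contains its source, omits its sink, and has no outgoing arc in it. This is possible exactly when the sink is unreachable. In all other cases its contribution is nonnegative, and the empty set attains zero. Unused switches likewise have minimum contribution zero. ∎

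**Parameters.** The reduction uses positive integers $N,d,g,\rho$, with $d$ a power of two, such that
$$\ell^4\le d\le N,\qquad\rho\le g,\qquad g(N+d)\le2n/3,\qquad\varepsilon\rho\sqrt d\le\ell^{-2}.\tag{4}$$
Set
$$q=\lfloor N/9\rfloor,\qquad M=\lfloor d/\ell^4\rfloor,\qquad K=\lfloor\ell\sqrt d\rfloor,\qquad\eta=2\sqrt{M\ell}.$$
For large $n$, we have $K\le d$ and $K\eta\le2d/\sqrt\ell\le d/2$.

**Alice's graph.** Alice builds a simple bipartite graph $A$ with $g$ left groups of size $N$ and $g$ right groups of size $d$. Fix a $\rho$-regular bipartite graph on the groups, and call each of its $g\rho$ edges a *block*. Each block encodes $M$ strings, so $I=g\rho M$.

Consider a block with groups $L,R$, and rename its strings $x^1,\dots,x^M$. Take rows $\chi_1,\dots,\chi_M\in\{\pm1\}^R$ of a Hadamard matrix that are orthogonal to the all-ones vector. Put $R_j=\{v\in R:\chi_j(v)=1\}$. Let $e_A(u,R_j)$ count the neighbors of $u$ in $R_j$.

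**Lemma 4.5.** With probability $1-o(1)$ over her strings, Alice can choose $A$ so that, in every block, all $u\in L$ and $j\in[M]$ satisfy
$$\big|2e_A(u,R_j)-d/2+K\alpha^{x^j}(u)\big|\le\eta.\tag{5}$$

*Proof.* For $u\in L$, define a vector $a^*\in\mathbb R^R$ by
$$a^*(v)=\frac12-\frac Kd\sum_{j=1}^M\alpha^{x^j}(u)\chi_j(v).$$
By (1), the sum exceeds $\eta$ in absolute value with probability at most $2e^{-2\ell}=o(n^{-2})$. So with probability $1-o(1)$, all these vectors, over all blocks, lie in $[0,1]^R$. Orthogonality gives
$$\langle a^*,\mathbf 1+\chi_j\rangle=d/2-K\alpha^{x^j}(u)\qquad(j\in[M]).$$

The points of $[0,1]^R$ satisfying these $M$ equations form a nonempty polytope. A vertex of it has at most $M$ fractional coordinates. Round those coordinates independently and without bias. By (1), each inner product changes by more than $\eta$ with probability at most $2e^{-2\ell}<1/M$. Some rounding therefore changes none by more than $\eta$. Use it as the adjacency vector of $u$ in $R$. ∎

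If the event of Lemma 4.5 fails, Alice uses the empty graph. Her message will always include the degree sequence of $A$, which takes $O(n\ell)$ bits.

**Bob's graph.** Suppose Bob's index names the $j$th string $x$ of the block $(L,R)$. He forms $G$ by adding vertices $s,t$ and the following edges to $A$.

1. Each $v\in R_j$ is joined to $s$, and every other vertex $v$ of $A$ outside $L$ is joined to $t$. The edge has weight $\deg_A(v)+1$.
2. Each edge of $\Gamma$ is added on $L$ with weight $K$.
3. For $u\in L$, let $\gamma(u)=K\beta(u)-\deg_A(u)+d/2$. If $\gamma(u)>0$, join $u$ to $t$ with weight $\gamma(u)$. If $\gamma(u)<0$, join $u$ to $s$ with weight $-\gamma(u)$.

Bob can compute
$$Z=\sum_{v\in R_j}\deg_A(v)+\sum_{u\in L}\max\{0,-\gamma(u)\}.$$
Left degrees in $A$ are at most $\rho d$, and right degrees are at most $\rho N$. Thus $|\gamma(u)|\le6\rho d$ and $Z\le7\rho Nd$.

**Lemma 4.6.** If Bob can estimate $\lambda_G(s,t)$ with additive error $O(\varepsilon\rho Nd)$ and probability at least $2/3$, then Alice's message has $\Omega(g\rho Nd/\ell^4)$ bits.

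*Proof.* In a minimum cut, each vertex from step 1 lies on the side of its terminal, since otherwise moving it would improve the cut. The source side is therefore $\{s\}\cup R_j\cup S$ for some $S\subseteq L$. As $A$ is bipartite,
$$w_A(S\cup R_j)=\sum_{v\in R_j}\deg_A(v)+\sum_{u\in S}\big(\deg_A(u)-2e_A(u,R_j)\big).$$
Adding Bob's edges and applying (5), the value of this cut is within $\eta N$ of
$$Z+K\big(|\partial_\Gamma S|+\alpha^x(S)+\beta(S)\big).$$
The choice $S=\emptyset$ has value exactly $Z$, so
$$\lambda_G(s,t)\le Z\le7\rho Nd.\tag{6}$$

Assume that (5) holds and that at least $h/2$ tuples are clean. By Lemma 4.4,
$$\zeta=0\ \Rightarrow\ \lambda_G(s,t)\ge Z-\eta N,\qquad\quad \zeta=1\ \Rightarrow\ \lambda_G(s,t)\le Z-Kh+\eta N.$$
Here $Kh=\Omega(N\sqrt d/\ell)$. On the other hand, $\eta N=O(N\sqrt d/\ell^{3/2})$, and by (4) the estimation error is $O(N\sqrt d/\ell^2)$.

Comparing the estimate with $Z-Kh/2$ therefore recovers $\zeta$ with probability at least $2/3-0.002-o(1)>0.51$. By Lemma 4.3, the message has more than $g\rho Mq/1000$ bits. ∎

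*Proof of Theorem 2.* First, $\Omega(n)$ bits are always necessary. Alice inserts $sv_e$ for each $e$ with $x_e=1$, and Bob inserts $v_jt$. Then $\lambda_G(s,t)=x_j$, and Lemma 2.3 applies.

This proves the theorem when $\varepsilon>\ell^{-10}$, so assume $\varepsilon\le\ell^{-10}$. It also shows that appending the degree sequence to the algorithm's memory lengthens the message by at most a factor $O(\ell)$.

Alice runs the algorithm on $A$, and Bob continues with his edges. By (6) and Lemma 4.6, the algorithm needs $\widetilde\Omega(g\rho Nd)$ bits. It remains to choose parameters.

*Weighted graphs.* Take $g=\rho=1$ and $N=\lfloor n/3\rfloor$. Let $d$ be the largest power of two not exceeding $\min\{N,\varepsilon^{-2}\ell^{-4}\}$. Then (4) holds, and $Nd=\widetilde\Omega(\min\{n/\varepsilon^2,n^2\})$.

*Simple graphs.* Put $\kappa=\min\{\varepsilon^{-2},(\varepsilon n)^{2/3}\}$, so that $B(n,\varepsilon)=n\sqrt\kappa/\varepsilon$. Let $N=d$ be the least power of two that is at least $\max\{\ell^4,\kappa/\ell^{20}\}$, and take
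$$\rho=\Big\lfloor\frac1{\varepsilon\sqrt d\,\ell^7}\Big\rfloor,\qquad g=\Big\lfloor\frac n{12d}\Big\rfloor.$$
Since $\varepsilon\sqrt d\le\sqrt2\,\ell^{-8}$, we have $\rho\ge1$. Since $\varepsilon\ge1/n$,
$$\rho d^2\le\frac{d^{3/2}}{\varepsilon\ell^7}\le\frac{3\max\{\ell^6,\varepsilon n\}}{\varepsilon\ell^7}\le\frac{3n}\ell.\tag{7}$$
In particular $\rho\le g$, and (4) holds. Also $g\rho Nd=\widetilde\Omega(n\sqrt d/\varepsilon)=\widetilde\Omega(B(n,\varepsilon))$.

Alice's graph is already simple, and Bob removes his weights as follows.

- He enlarges each terminal to a clique of $\lfloor n/3\rfloor$ vertices.
- He replaces an edge of weight $\omega$ to a terminal by $\omega$ edges to distinct vertices of its clique. This is possible because $\omega\le6\rho d=o(n)$.
- He replaces each edge of $\Gamma$ by $K$ paths of length two through new vertices.

The graph $A$ has at most $n/6$ vertices, and by (7) the paths use at most $2NK=o(n)$ more. So the result fits on $n$ vertices. Splitting a clique cuts at least $\lfloor n/3\rfloor-1$ edges, which exceeds $Z$ by (6) and (7). Hence the minimum $s$–$t$ cut value is unchanged. ∎

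### 4.5 Applications: Maximum Cut and Global Minimum Cut

*Proof of Corollary 3.* For the upper bound, store a cut sparsifier or the whole graph. The $\Omega(n)$ bound of [KK19] handles $\varepsilon>\ell^{-10}$ and absorbs the degree sequence as before. Otherwise take the weighted instance $G$ above. Its total weight is $W=O(Nd)$.

Form $G'$ with two copies $v_0,v_1$ of every vertex:

- Replace each edge $uv$, with $u<v$, by an edge $u_0v_1$ of the same weight.
- Join $v_0$ to $v_1$ with weight equal to the weighted degree of $v$ in $G$.
- Join $s_0$ to $t_0$ with weight $W$.

Bob knows the weights in the last two steps, and $G'$ has total weight $4W$.

In any bipartition, moving $v_1$ opposite to $v_0$ does not decrease the cut value. After doing this for all $v$, an edge $u_0v_1$ is uncut exactly when $u_0$ and $v_0$ are separated. If $s_0,t_0$ are separated, the uncut weight is the value of the corresponding $s$–$t$ cut of $G$. Otherwise it is at least $W\ge\lambda_G(s,t)$.

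The maximum cut value is therefore $4W-\lambda_G(s,t)$. A $(1\pm\varepsilon)$ estimate gives $\lambda_G(s,t)$ with additive error $O(\varepsilon Nd)$, and Lemma 4.6 applies. ∎

*Proof of Corollary 4.* The upper bound follows from Theorem 1. For $\varepsilon>\ell^{-10}$, the lower bound is in [DGL+25]. Otherwise we apply their method of querying a cut through two cliques to our graph $A$, with the parameters for simple graphs.

For each $S\subseteq L$, Bob restarts from Alice's memory state. He splits the vertices outside $A$ into two cliques of size at least $n/3$. He joins $S\cup R_j$ completely to the first clique and the rest of $A$ completely to the second.

The cut between these two sides has value $w_A(S\cup R_j)\le2\rho Nd=o(n)$. Every other cut has value at least $n/3-1$. A deterministic algorithm is correct for every $S$, so Bob learns all the values $w_A(S\cup R_j)$ with additive error $2\varepsilon\rho Nd$. They determine $\lambda_G(s,t)$ with the same error, and Lemma 4.6 applies. ∎

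## 5 Exact Minimum $s$–$t$ Cut in Random-Order Streams

### 5.1 The Algorithm

Let $m$ be the number of edges. If $m\le n^{3/2}$, we store the graph. Otherwise, suppose for now that we are given an integer $m_1$ with $m/\sqrt n\le m_1<2m/\sqrt n$.

The algorithm clusters the vertices using a first sample. It uses a second sample to find vertices whose edges mostly stay in their cluster. For a vertex $v$, let $d_v$ be its degree in $G$, and let $o_v$ count its edges to other clusters.

> **Algorithm 2: AllPairsRandomOrder$(m_1)$**
>
> 1. Store the first $m_1$ edges as $H$. Partition $V$ into *clusters* that induce $1$-expanders in $H$ (Lemma 2.1).
> 2. Store the next $100\ell m_1$ edges as $H'$.
> 3. Estimate each $d_v$ and $o_v$ by the corresponding count in $H$, plus $\sqrt n/(100\ell)$ times the count in $H'$. Call $v$ a *core* vertex if the estimates satisfy $\hat d_v>24\hat o_v+73\sqrt n$.
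> 4. Create a new vertex $z_X$ for each cluster $X$. If a later edge $uv$ joins two core vertices of one cluster $X$, discard it and add $1$ to the weights of $uz_X$ and $vz_X$. Store all other edges.
> 5. Return the graph $G^*$ formed by the stored edges and the weighted stars.

For each pair $s\ne t$, fix a minimum $s$–$t$ cut $S_{st}$ of $G$, independently of the arrival order.

**Lemma 5.1.** With high probability:

1. $|\partial_HS_{st}|\le4\sqrt n$ for all pairs.
2. At most $16n^{3/2}\ell$ edges of $G$ join different clusters.
3. Every core vertex has $d_v>2o_v+8\sqrt n$, and every other vertex has $d_v=O(o_v+\sqrt n)$.

*Proof.* Each $S_{st}$ has fewer than $n$ edges, so $\mathbb E|\partial_HS_{st}|\le2\sqrt n$. Part 1 follows from (2) and a union bound.

Consider a fixed partition crossed by more than $16n^{3/2}\ell$ edges of $G$. In expectation, at least $16n\ell$ of them lie in $H$. By (2), the probability that at most $n\ell$ do is at most $e^{-2n\ell}$. There are at most $n^n\le e^{n\ell}$ partitions, and at most $n\ell$ edges of $H$ cross the chosen one. This proves part 2.

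For part 3, condition on $H$, which fixes the clusters. Then $H'$ is a uniform sample of the remaining edges, at a rate between $100\ell/\sqrt n$ and $300\ell/\sqrt n$. By (2), a count in $H'$ with mean $\nu$ lies in $[\nu/2-100\ell,\ 2\nu+100\ell]$, except with probability at most $2e^{-25\ell}$. Thus, with high probability, each of the quantities $y\in\{d_v,o_v\}$ satisfies
$$y/2-\sqrt n\le\hat y\le6y+\sqrt n.$$
For a core vertex this gives $6d_v+\sqrt n>12o_v+49\sqrt n$. For any other vertex it gives $d_v/2-\sqrt n\le144o_v+97\sqrt n$. ∎

*Proof of Theorem 5.* Assume the conclusions of Lemma 5.1. Each discarded edge $uv$ is represented in $G^*$ by a path $u,z_X,v$. A cut separating $u$ from $v$ must cut this path. So every cut of $G^*$ has value at least that of its restriction to $G$.

Conversely, fix $s,t$ and a cluster $X$. Let $U$ be the smaller of $X\cap S_{st}$ and $X\setminus S_{st}$. Since $H[X]$ is a $1$-expander, $|U|\le|\partial_HS_{st}|\le4\sqrt n$.

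Let $v\in U\setminus\{s,t\}$. Because $G$ is simple, at least $d_v-o_v-|U|$ edges at $v$ cross $S_{st}$. At most $d_v/2$ do, since otherwise moving $v$ would improve the cut. Hence $d_v\le2o_v+8\sqrt n$, and $v$ is not a core vertex.

The set $U$ contains at most one of $s,t$, and therefore at most one core vertex. So no discarded edge has both endpoints in $U$. Place $z_X$ on the side opposite to $U$, and do so for every cluster. Each representing path now contributes exactly as much as its discarded edge.

It follows that $\lambda_{G^*}(s,t)=\lambda_G(s,t)$, and that every minimum $s$–$t$ cut of $G^*$ restricts to one of $G$.

**Space Complexity.** The two samples have $O(n^{3/2}\ell)$ edges. Every other stored edge joins different clusters or has a non-core endpoint. By parts 2 and 3 of Lemma 5.1, there are $O(\sum_vo_v+n^{3/2})=O(n^{3/2}\ell)$ such edges. The stars need $n$ counters.

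If $m$ is unknown, run one copy for each power of two $m_1\le2n^{3/2}$, and stop any copy that exceeds the space bound. At the end, use the copy with the correct $m_1$. This costs a factor $O(\ell)$. ∎

**Time Complexity.** As in Section 4.2, using [KRV09] in step 1 gives polynomial time. The bound in part 2 of Lemma 5.1 then grows by a factor $O(\log^2n)$. Each query is one maximum flow computation in $G^*$.

### 5.2 The Lower Bound

Let $k=2\lfloor\sqrt n/100\rfloor$. A *ladder* has layers $V_0,\dots,V_k$ of $k$ vertices each, and every layer is divided into $k/2$ ordered pairs.

A *cell* consists of a pair $(b,b')$ in some layer $V_{i-1}$ and a pair $(a,a')$ in $V_i$. It stores one bit. Its edges are $ba,b'a'$ if the bit is $1$, and $ba',b'a$ if the bit is $0$. There are $k^3/4$ cells, and consecutive layers always form a $k/2$-regular bipartite graph.

Join each vertex of $V_0$ to $s$, and each vertex of $V_k$ to $t$, by $k/2$ paths of length two. To *query* a cell, add the two edges $sa$ and $bt$.

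**Lemma 5.2.** If the queried cell stores the bit $x$, the maximum $s$–$t$ flow in the ladder has value $k^2/2+x$.

*Proof.* Send one unit from the $s$ end toward the $t$ end along every non-query edge. By regularity, this is a flow of value $k^2/2$.

In the residual graph, non-query edges can only be traversed backward. An augmenting path must therefore start with $sa$, end with $bt$, and move backward from $a$ to $b$ in between. Such a path exists exactly when $ab$ is an edge, that is, when $x=1$. The value cannot exceed $\deg(s)=k^2/2+1$. ∎

*Proof of Theorem 6.* Take $100$ ladders that share only $s$ and $t$. Together they form a simple graph on fewer than $n$ vertices. Fill all cells with independent uniform bits, and query an independent uniform cell in each ladder. By Lemma 5.2, $\lambda_G(s,t)$ equals $50k^2$ plus the sum of the queried bits.

Give every edge a *slot*: two per cell, two for each ladder's query, and one per remaining edge. Label the slots early or late by independent fair coins. Stream the early slots in random order and then the late slots in random order. The resulting order is uniform and independent of the graph.

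Call a cell *early* if both its slots are early. Call a ladder *good* if its queried cell is early and both query slots are late. Ladders are good independently with probability $1/16$. Except with probability $(15/16)^{100}+o(1)<0.01$, some ladder is good and every ladder has at least $k^3/20$ early cells.

In this case, condition on the following:

- the labels and the order of the slots, and the algorithm's coins;
- the identity of the first good ladder;
- the queries in all other ladders;
- all bits except those in the early cells of the first good ladder.

The unrevealed bits are uniform, and the unrevealed query is an independent uniform choice among their cells. The memory state after the early edges depends only on these bits. The late edges depend only on the query. A correct output determines the queried bit, so this is an instance of Index.

If the memory has at most $k^3/2000$ bits, Lemma 2.3 bounds the overall success probability by $0.6+0.01<2/3$. Since $k^3=\Omega(n^{3/2})$, the theorem follows. ∎
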